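\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cd}{\mathsf{CD}}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\di}{\mathsf d}
\newcommand{\m}{\mathfrak m}
\newcommand{\Leb}{\mathscr L}
\newcommand{\Haus}{\mathscr H}
\newcommand{\de}{\,\mathrm d}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
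\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{\textbf{Flat tangents and rectifiability of $\cd(K,N)$ spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the tangents of $\cd(K,N)$ spaces without assuming infinitesimal Hilbertianity, non-branching, density bounds or uniqueness of tangents. Firstly, we prove that at almost every point some tangent is a union of isometric copies of a normed space, whose dimension is the analytic dimension of that tangent. This extends to arbitrary spaces the fact that a sub-Finsler Carnot group satisfying the $\cd$ condition is abelian. Secondly, we show that this tangent is the normed space itself if $N<4$ and, for any $N$, if the norm satisfies a mild condition. Finally, we prove that the part of a $\cd(K,N)$ space with analytic dimension equal to $1$ or greater than $N-1$ is rectifiable. In particular, every $\cd(K,N)$ space with $N<3$ is rectifiable. The main tool is a Frobenius-type theorem, which replaces the splitting theorem and follows from an energy inequality for the Hopf--Lax semigroup.
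\end{abstract}

\tableofcontents

\section{Introduction}

The curvature-dimension condition $\cd(K,N)$ of Sturm \cite{Stu} and Lott--Villani \cite{LV} is satisfied by Riemannian and Finsler manifolds with the corresponding bounds, and by finite-dimensional normed spaces. A basic problem of the theory is whether every $\cd(K,N)$ space looks like a normed space at small scales. For infinitesimally Hilbertian spaces the answer is positive. Gigli, Mondino and Rajala \cite{GMR} found a Euclidean tangent at almost every point, and Mondino and Naber \cite{MN} then proved rectifiability. Both results rest on Gigli's splitting theorem \cite{Gig}, which already fails for normed spaces.

For general $\cd(K,N)$ spaces, progress has come from sub-Finsler geometry. Borza, Magnabosco, Rossi and Tashiro \cite{BMRT} proved that the three-dimensional Heisenberg group fails the $\cd$ condition for every norm, and conjectured the same for all non-abelian Carnot groups. Their motivation was Le Donne's theorem \cite{LD} that unique tangents are Carnot groups. Magnabosco and Rossi \cite{MR} have recently proved the conjecture. Together with \cite{MMR}, this gives the rectifiability of $\cd(K,N)$ spaces with unique tangents and with positive and finite densities. Li \cite{Li} removed the uniqueness assumption in the non-collapsed case, using only the measure contraction property.

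When tangents are not unique, they need not carry a group structure, dilations or even a manifold structure. Our main result shows that the $\cd$ condition still forces commutativity. Recall that a $\cd(K,N)$ space has almost everywhere a Cheeger tangent space $T_x\X$, whose dimension is called the \emph{analytic dimension} at $x$. For a Carnot group, it is the dimension of the first layer.

\begin{theorem}\label{thm:tangent}
Let $(\X,\di,\m)$ be a $\cd(K,N)$ space, with $K\in\R$ and $N\in(1,\infty)$. For $\m$-a.e.\ $x\in\X$ there are a tangent $(\Y,\di_\Y,\m_\Y)$ at $x$ and a normed space $V$ of dimension $n$, with $\dim T_x\X\le n\le N$, such that:
\begin{itemize}
\item[(i)] $\Y$ has analytic dimension $n$ almost everywhere, every point of $\Y$ lies in an isometric copy of $V$, and $\m_\Y$ is an integral of the Lebesgue measures of such copies;
\item[(ii)] if $n>N-1$, or if the norm of $V$ is round, then $\Y$ is isometric to $V$ and $\m_\Y$ is a multiple of the Lebesgue measure.
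\end{itemize}
\end{theorem}

Roundness is a weak second-order non-degeneracy condition, required at only $n$ points of the unit sphere (Definition \ref{def:blowup}). Planar norms and polyhedral norms are round, and so are $C^{1,1}$ norms and strongly convex norms (Proposition \ref{prop:round}).

Item (i) contains the theorem of \cite{MR}, with a different proof and for any reference measure of full support. Item (ii) gives the following extension of \cite{GMR}, where $\Ch$ denotes the Cheeger energy.

\begin{corollary}\label{cor:normed}
A $\cd(K,N)$ space has at almost every point a tangent which is a normed space with a multiple of the Lebesgue measure, in each of the following cases:
\begin{itemize}
\item[(a)] $N<4$;
\item[(b)] for some $c>0$, the quantity $\Ch(f+g)+\Ch(f-g)-2\Ch(f)-c\Ch(g)$ is non-negative for all $f,g\in W^{1,2}$, or is non-positive for all $f,g\in W^{1,2}$;
\item[(c)] the metric tangent is unique at almost every point.
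\end{itemize}
\end{corollary}

We also obtain rectifiability results with no assumption on the norms, the densities or the tangents. We call a set $U$ \emph{$n$-rectifiable} if $\m|_U\ll\Haus^n$ and $U$ is covered, up to a null set, by countably many bi-Lipschitz images of subsets of $\R^n$.

\begin{theorem}\label{thm:rect}
Let $(\X,\di,\m)$ be a $\cd(K,N)$ space, and let $n=1$ or $n>N-1$. Then the set where $\X$ has analytic dimension $n$ is $n$-rectifiable, and at almost every point $x$ of this set the only tangent is $T_x\X$. In particular, if $N<3$, then $\X$ is the union of a $1$-rectifiable set, a $2$-rectifiable set and a null set.
\end{theorem}

We now describe the proof. By a theorem of Cheeger, Kleiner and Schioppa \cite{CKS}, a typical tangent projects onto $T_x\X$, and straight lines of $T_x\X$ lift to measure-preserving families of lines. Iterating the blow-up, as in \cite{Sch}, we reach a tangent on which such a projection is a global Cheeger chart. We call it a \emph{model}. Its coordinate vector fields $X_v$ play the role of the left-invariant horizontal fields of a Carnot group. The core of the paper is Theorem \ref{thm:model}, which integrates them to a family of flats.

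The proof has three steps. In Section \ref{sec:energy} we turn entropy convexity into an energy inequality for the Hopf--Lax semigroup, by means of a family of obstacle problems. In Section \ref{sec:weak} we apply it near a line and prove that the fields $X_v$ commute in a weak sense. This alone does not make their flows commute, as branched covers of the plane show. In Section \ref{sec:strong} we use the exact constant in the energy inequality to approximate a flow by $C/\eps$-Lipschitz functions with error $o(\eps)$, which is just enough to conclude.

The idea of forcing horizontal fields to commute appears, for sub-Riemannian manifolds, in the work of Rizzi and Stefani \cite{RS}. Measure-preserving flows along lines appear in Ohta's splitting theorem for smooth Finsler manifolds \cite{Oht}. Section \ref{sec:energy} is related to the propagation of Laplacian bounds by the Hopf--Lax semigroup in \cite{MS}. The convex analysis of Subsection \ref{sec:blowups} is a variant of \cite[Sec.\ 3]{MR}.

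We do not prove that all $\cd(K,N)$ spaces are rectifiable, nor that they all have normed tangents. The proof of Theorem \ref{thm:rect} shows that both statements would follow from positive answers to the next two questions.

\begin{question}
Is every model a normed space, even when the norm is not round? Do the tangents at almost every point $x$ of a $\cd(K,N)$ space have analytic dimension $\dim T_x\X$?
\end{question}

\section{Preliminaries}

\subsection{The curvature-dimension condition and tangents}

All metric measure spaces are complete and separable, have more than one point, and carry a measure of full support which is finite on bounded sets. We write $\Lip(f)$ for the Lipschitz constant of $f$, $\lip f(x):=\limsup_{y\to x}|f(y)-f(x)|/\di(x,y)$, and $\Lip_c$ for the space of compactly supported Lipschitz functions. We set $e_t(\gamma):=\gamma_t$ and $\Ent(\rho\m):=\int\rho\log\rho\de\m$.

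\begin{definition}
A metric measure space satisfies $\cd(0,\infty)$ if, for all probability measures $\mu_0,\mu_1$ with finite second moment and finite entropy, there is a probability measure $\Pi$ on geodesics such that $(e_0,e_1)_\#\Pi$ is a $\di^2$-optimal coupling of $\mu_0$ and $\mu_1$, and $\mu_t:=(e_t)_\#\Pi$ satisfies
\begin{equation}\label{eq:cd}
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1)\qquad\forall\,t\in[0,1].
\end{equation}
\end{definition}

For the $\cd(K,N)$ condition we refer to \cite{Stu}, as we only use the consequences listed in this section. Both $\cd(K,N)$ spaces and doubling $\cd(0,\infty)$ spaces are proper, geodesic and locally doubling. By \cite{Raj}, they satisfy locally the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\int_{B(x,r)}|f-f_{B(x,r)}|\de\m\le Cr\int_{B(x,2r)}\lip f\de\m.
\end{equation}
Hence $\Ch(f)=\frac12\int(\lip f)^2\de\m$ for $f\in\Lip_c$, by \cite{Che}.

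A \emph{tangent} at $x$ is a pointed measured Gromov--Hausdorff limit of $(\X,\di/r_j,c_j\m,x)$, where $r_j\to0$ and the $c_j$ are normalizing constants. For a $\cd(K,N)$ space, the following facts hold.
\begin{itemize}
\item[(T1)] Every tangent is a $\cd(0,N)$ space. In particular, it is a doubling $\cd(0,\infty)$ space of Hausdorff dimension at most $N$, and the measure of its balls grows at most like $R^N$ \cite{Stu,GMS}.
\item[(T2)] For a.e.\ $x$, a tangent at any point of a tangent at $x$ is again a tangent at $x$ \cite[Thm.\ 3.2]{GMR}.
\item[(T3)] Along a converging sequence of rescalings, the Cheeger energies converge in the sense of Mosco \cite[Thm.\ 6.8]{GMS}.
\end{itemize}

\subsection{Charts and linear structures}

A \emph{chart} of dimension $n$ is a Borel set $U$ together with a Lipschitz map $\varphi:\X\to\R^n$ such that, for every Lipschitz $f$ and a.e.\ $x\in U$, there is a unique covector $df(x)$ with
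\[
f(y)=f(x)+df(x)\big(\varphi(y)-\varphi(x)\big)+o(\di(x,y)).
\]
By \cite{Che}, the spaces above are covered by countably many charts, up to a null set. For a.e.\ $x\in U$, the space $T_x\X$ is $\R^n$ with the norm dual to $\xi\mapsto\lip(\xi\circ\varphi)(x)$.

\begin{definition}
Let $(V,\|\cdot\|)$ be a normed space of dimension $n$ and let $\pi:\Y\to V$ be $1$-Lipschitz. For $v\in V$, a \emph{$v$-line} is a $\|v\|$-Lipschitz curve $\gamma:\R\to\Y$ with $\pi\gamma_t=\pi\gamma_0+tv$. We call $\pi$ a \emph{linear structure of rank $n$} on $(\Y,\di,\m)$ if, for every $v$, there is a measure $\eta_v$ on $v$-lines with $(e_t)_\#\eta_v=\m$ for all $t$.
\end{definition}

\begin{theorem}[{\cite[Thm.\ 1.11 and Sec.\ 7]{CKS}}]\label{thm:CKS}
Let $(U,\varphi)$ be a chart in one of the spaces above. For a.e.\ $x\in U$ and every sequence of rescalings at $x$ converging to a tangent $\Y$, the rescalings of $\varphi$ subconverge to a linear structure $\Y\to T_x\X$.
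\end{theorem}

In \cite{CKS} the conclusion is written as $\m=\int\gamma_\#\Leb^1\de P(\gamma)$, with $P$ a measure on $v$-lines and $\|v\|=1$. One obtains $\eta_v$ as the image of $P\otimes\Leb^1$ under $(\gamma,s)\mapsto\gamma_{s+\cdot}$, and the other values of $\|v\|$ by reparametrization.

If $\Y$ is proper, the Arzel\`a--Ascoli theorem gives a $v$-line through every point. Therefore
\begin{equation}\label{eq:slope}
\lip(\xi\circ\pi)\equiv\|\xi\|_*\qquad\forall\,\xi\in V^*.
\end{equation}

\section{The geometry of model spaces}

\begin{definition}
A \emph{model} is a doubling $\cd(0,\infty)$ space $(\Y,\di,\m)$ with a linear structure $\pi:\Y\to V$ such that $(\Y,\pi)$ is a chart.
\end{definition}

A sub-Finsler Carnot group, with the projection onto its first layer, satisfies all the requirements except possibly the curvature bound. The following theorem is proved in Section \ref{sec:strong}.

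\begin{theorem}\label{thm:model}
Let $\pi:\Y\to V$ be a model of rank $n$. There is a measure $\nu$ on the set of isometric embeddings $\iota:V\to\Y$ with $\pi\circ\iota=\mathrm{id}$, such that
\begin{equation}\label{eq:flats}
\m=\int\iota_\#\Leb^n\de\nu(\iota).
\end{equation}
If the norm of $V$ is round, or if $\Haus^{n+1}(\Y)=0$, then $\pi$ is an isometry.
\end{theorem}

We fix a model until the end of Section \ref{sec:strong}. We write $\langle f,g\rangle:=\int fg\de\m$, and $\|\cdot\|_1$ for the $L^1$ norm on $\Y$ or on $[0,1]\times\Y$.

\subsection{Vector fields and their flows}

Set $X_vf:=df(v)$ and $D_v:=\partial_t+X_v$. By \eqref{eq:slope}, $\lip f=\|df\|_*$ at the differentiability points of $f$. If $F$ is Lipschitz on $[0,1]\times\Y$, then
\begin{equation}\label{eq:chain}
\tfrac{\mathrm d}{\mathrm dt}F(t,\gamma_t)=D_vF(t,\gamma_t)\qquad\text{for $\Leb^1\otimes\eta_v$-a.e.\ }(t,\gamma).
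\end{equation}
To see this, split the increment at $(t,\gamma_{t+\tau})$. The spatial difference quotient converges a.e.\ to $X_vF$. The temporal one converges to $\partial_tF$ in $L^1_{\rm loc}$, because the maps $(t,\gamma)\mapsto(t,\gamma_{t+\tau})$ preserve the measure and converge uniformly as $\tau\to0$. Integrating \eqref{eq:chain}, we obtain
\begin{equation}\label{eq:parts}
\int X_vf\de\m=0,\qquad\langle X_vf,g\rangle=-\langle f,X_vg\rangle\qquad\forall\,f,g\in\Lip_c,
\end{equation}
and
\begin{equation}\label{eq:drift}
\int|F(t,\gamma_t)-F(0,\gamma_0)|\de\eta_v\le\|D_vF\|_1\qquad\forall\,t\in[0,1].
\end{equation}

We call $v\neq0$ \emph{extreme} if it is an extreme point of the closed ball of radius $\|v\|$.

\begin{lemma}\label{lem:flow}
Let $v$ be extreme. There is exactly one measure on $\{(x,y):\pi y-\pi x=v,\ \di(x,y)=\|v\|\}$ with both marginals equal to $\m$, and it is induced by an a.e.\ invertible map.
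\end{lemma}

\begin{proof}
One such measure is $(e_0,e_1)_\#\eta_v$. Let $\sigma$ be any of them. Take $u=\di(\cdot,x_0)+c$, with $c$ such that $\mu_0:=e^{-u}\m$ is a probability measure, and let $\mu_1$ be the second marginal of $e^{-u(x)}\sigma$. The density of $\mu_1$ is the conditional expectation of $e^{-u(x)}$ given $y$. By Jensen's inequality $\Ent(\mu_1)\le\Ent(\mu_0)$, with equality only if $u(x)$ is $\sigma$-a.e.\ a function of $y$.

Let $\Pi$ satisfy \eqref{eq:cd}. Its mean squared speed is at most $\|v\|^2$, while the mean of $(\pi\gamma)'$ with respect to $\Leb^1\otimes\Pi$ is $v$. Since $v$ is extreme, $(\pi\gamma)'=v$ almost everywhere. Using $\Ent(\mu_t)\geq-\int u\de\mu_t$, we get
\[
\Ent(\mu_1)-\Ent(\mu_0)\geq\lim_{t\to0}\int\frac{u(\gamma_0)-u(\gamma_t)}t\de\Pi=\int X_v(e^{-u})\de\m=0,
\]
where the last equality follows from \eqref{eq:parts} with a cut-off. So equality holds in Jensen's inequality. Letting $x_0$ vary in a countable dense set, we see that $x$ is $\sigma$-a.e.\ a function of $y$. The same argument for $-v$ shows that $y$ is a function of $x$. Applying this to the average of two such measures gives uniqueness.
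\end{proof}

Thus an extreme $v$ generates a measure-preserving flow $\Phi_t$, with $\gamma_{s+t}=\Phi_t(\gamma_s)$ for $\eta_v$-a.e.\ $\gamma$. The operators $U_tf:=f\circ\Phi_{-t}$ form a strongly continuous group of isometries of $L^1$, and $\frac{\mathrm d}{\mathrm dt}U_tf=-U_tX_vf$ for $f\in\Lip_c$. If $v_j\to v$, with $v_j$ not necessarily extreme, then uniqueness forces $(e_0,e_t)_\#\eta_{v_j}$ to converge weakly to $(e_0,e_t)_\#\eta_v$. Approximating $f$ and $U_tf$ in $L^1$ by continuous functions, we deduce
\begin{equation}\label{eq:stability}
\int|U_tf(\gamma_t)-f(\gamma_0)|\de\eta_{v_j}\to0\qquad\forall\,f\in L^1.
\end{equation}

\subsection{Piecewise affine functions}\label{sec:affine}

We call $f\in\Lip_c$ \emph{piecewise affine} if there are distinct affine functions $L_0=0,L_1,\dots$ on $V$, and disjoint Borel sets $O_k$ covering almost all of $\Y$, such that $f=L_k\circ\pi$ on $O_k$. We take $O_0=\{f=0\}$. If $q_k$ is the linear part of $L_k$, then $df=q_k$ a.e.\ on $O_k$. Let $\A$ be the set of non-positive piecewise affine functions.

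\begin{lemma}\label{lem:dense}
The span of $\A$ is dense in $\Lip_c$ for the norm $\|f\|_1+\|df\|_1$.
\end{lemma}

\begin{proof}
Piecewise affine functions form a vector lattice, so they all lie in the span of $\A$. Let $f_0\in\Lip_c$ be supported in a bounded open set $\Omega$, and let $(\eps_i)$ be positive and summable. Suppose that $f_i$ is affine in $\pi$ on each of finitely many closed balls, with union $C_i$, where $C_0=\emptyset$.

By Vitali's theorem, half of the measure of $\Omega\setminus C_i$ is covered by finitely many disjoint balls $\bar B(y,2r)\subset\Omega\setminus C_i$, with $r\le1$, on which $|f_i-L\circ\pi|\le\eps_ir$. Here $L$ is the first-order expansion of $f_i$ at $y$. On each ball replace $f_i$ by $(1-\chi)f_i+\chi L\circ\pi$, where $\chi$ is a $1/r$-Lipschitz cut-off equal to $1$ on $\bar B(y,r)$. The new function satisfies $|f_{i+1}-f_i|\le\eps_i$ and $\Lip(f_{i+1})\le\Lip(f_i)+\eps_i$.

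By doubling, $\m(\Omega\setminus C_i)$ decays geometrically, so $\lim_if_i$ is piecewise affine. As $\sum\eps_i\to0$, these limits converge uniformly to $f_0$, and by \eqref{eq:parts} their differentials converge weakly in $L^2(\Omega)$. We conclude by Mazur's lemma.
\end{proof}

The next device will let us discard small errors near the affine pieces. Fix a smooth $\theta:\R\to[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Given $f\in\A$, $J\in\mathbb N$ and $\delta>0$, define
\[
\Psi(z,\tau):=\int_0^\tau\prod_{k=0}^J\theta\Big(\frac{s-L_k(z)}\delta\Big)\de s,\qquad\hat f:=\Psi(\pi,f),\qquad m_J:=\sum_{k>J}\m(O_k).
\]
Then $m_J\to0$ as $J\to\infty$. The function $\Psi$ is smooth, and Lipschitz uniformly in $\delta$. It satisfies $\Psi(z,0)=0$, $|\Psi-\tau|\le4(J+1)\delta$ and
\begin{equation}\label{eq:window}
0\le\partial_\tau\Psi\le1,\qquad\partial_\tau\Psi(z,\tau)=0\quad\text{if }|\tau-L_k(z)|\le\delta\text{ for some }k\le J.
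\end{equation}
Moreover, for fixed $J$,
\begin{equation}\label{eq:hat}
\hat f\to f\text{ uniformly}\quad\text{and}\quad d\hat f\to df\text{ in }L^1,\qquad\text{as }\delta\to0.
\end{equation}
Indeed, the preimage under $\pi$ of a hyperplane is null, since a transversal line meets it only once. So for a.e.\ $y\in O_l$ the numbers $L_k(\pi y)$ are distinct. For small $\delta$ the function $\Psi(z,L_l(z))-L_l(z)$ is then constant near $\pi y$, and \eqref{eq:hat} follows by dominated convergence.

\section{An energy inequality for the Hopf--Lax semigroup}\label{sec:energy}

In this section we compare the effect of the Hopf--Lax semigroup at time $1$ with its effect at time $0$. Let $H:=\frac12\|\cdot\|_*^2$. Fix $\xi\in V^*$ and $v\in\partial H(\xi)$, so that $\|v\|=\|\xi\|_*$, and define
\begin{align*}
h(p)=h_{\xi,v}(p)&:=H(\xi+p)-H(\xi)-p(v)\geq0,\\
c_t(x,y)&:=\frac{\di^2(x,y)}{2t}-\xi(\pi y-\pi x)+tH(\xi)\geq\frac{(\di(x,y)-t\|v\|)^2}{2t}.
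\end{align*}
We have $c_{t+s}(x,z)\le c_t(x,y)+c_s(y,z)$, with equality along geodesics. Along a $(v+w)$-line, $c_t(\gamma_0,\gamma_t)=th^*(w)$, where $h^*$ is the Legendre transform. In particular, $c_t$ vanishes along $v$-lines.

For a continuous, compactly supported $\phi\le0$ and $t\in(0,1]$, set $Q_0\phi:=\phi$ and
\[
Q_t\phi(y):=\min_{x\in\Y}\big(\phi(x)+c_t(x,y)\big),\qquad\G_t(\phi):=\int(\phi-Q_t\phi)\de\m.
\]
Then $\min\phi\le Q_t\phi\le0$, and $Q_t\phi$ vanishes at distance greater than $\|v\|+\sqrt{2\|\phi\|_\infty}$ from $\spt\phi$. The function $Q_t\phi+\xi\circ\pi-tH(\xi)$ is the usual Hopf--Lax evolution of $\phi+\xi\circ\pi$. Thus, if $\phi$ is Lipschitz, $Q_t\phi(y)$ is Lipschitz in $(t,y)$ and $\Lip(Q_t\phi)\le\Lip(\phi)+2\|v\|$. The inequality $Q_{t+s}\phi(y)\le Q_t\phi(x)+c_s(x,y)$ and \eqref{eq:chain} give
\begin{equation}\label{eq:sub}
D_{v+w}Q_t\phi\le h^*(w)\quad\text{a.e., for every }w\in V,\qquad\text{hence}\qquad\|D_vQ_t\phi\|_1=\G_1(\phi).
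\end{equation}
At a differentiability point of $\phi$, the quotient $(\phi-Q_t\phi)/t$ tends to $H(\xi+d\phi)-H(\xi)$ as $t\to0$. The upper bound follows from the first-order expansion, and the lower bound from testing with lines. By dominated convergence and \eqref{eq:parts},
\begin{equation}\label{eq:short}
\lim_{t\to0}\frac{\G_t(\phi)}t=\E(\phi):=\int h(d\phi)\de\m.
\end{equation}

\begin{prop}\label{prop:energy}
Let $\phi\in\Lip_c$ be non-positive. For $s>0$ define
\[
M(s):=\inf\Big\{\G_1(\psi)+s\int(\psi-\phi)\de\m\ :\ \psi\text{ continuous},\ \phi\le\psi\le0\Big\}.
\]
The infimum is attained at some $\psi_s$ with $\Lip(\psi_s)\le\max\{\Lip(\phi),\,2\|v\|+\sqrt{2\|\phi\|_\infty}\}$, and
\begin{equation}\label{eq:energy}
\int_0^\infty\frac{M(s)}{(1+s)^2}\de s\le\E(\phi).
\end{equation}
In particular, since $M$ is non-negative and non-decreasing, $M(1)\le2\E(\phi)$.
\end{prop}

\begin{proof}
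\emph{Step 1: existence.} For an admissible $\psi$, let
\[
\psi^\flat(x):=\max\Big\{\phi(x),\ \max_y\big(Q_1\psi(y)-c_1(x,y)\big)\Big\}.
\]
Then $\phi\le\psi^\flat\le\psi$ and $Q_1\psi^\flat=Q_1\psi$, so $\psi^\flat$ is at least as good a competitor. The inner maximum is attained where $c_1(x,y)\le\|\phi\|_\infty$, which gives the stated Lipschitz bound for $\psi^\flat$. Hence a minimizer exists by the Arzel\`a--Ascoli theorem.

\emph{Step 2: the contact set expands measure.} Let $\psi=\psi_s$ and
\[
\Gamma:=\{(x,y):Q_1\psi(y)=\psi(x)+c_1(x,y)\},\qquad\Gamma(A):=\{y:(x,y)\in\Gamma\text{ for some }x\in A\}.
\]
Let $A\subset\{\psi>\phi\}$ be compact, and let $\chi$ be continuous and compactly supported in $\{\psi>\phi\}$, with $1_A\le\chi\le1$. For small $\tau>0$ the function $\psi-\tau\chi$ is admissible, so
\[
(1+s)\int\chi\de\m\le\int\frac{Q_1\psi-Q_1(\psi-\tau\chi)}\tau\de\m.
\]
The last integrand lies in $[0,1]$, is supported in a fixed bounded set, and tends to $0$ outside $\Gamma(\spt\chi)$ as $\tau\to0$. Shrinking $\spt\chi$ to $A$, we obtain $\m(\Gamma(A))\geq(1+s)\m(A)$.

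The same holds for every compact subset of $A$. By the layer-cake formula,
\[
(1+s)\int_A\min_{\Gamma(x)}g\de\m(x)\le\int_{\Gamma(A)}g\de\m\qquad\text{for every continuous }g\geq0.
\]
By Hahn--Banach separation, that is, by the marriage theorem for measures \cite{Str}, there is a measure on $\Gamma$ with first marginal $\m|_A$ and second marginal at most $\m/(1+s)$.

\emph{Step 3: the curvature bound.} We claim that, for every Lipschitz $\psi'$ with $\phi\le\psi'\le\psi_s$,
\begin{equation}\label{eq:subharmonic}
\E(\psi')-\E(\psi_s)\geq\log(1+s)\int(\psi_s-\psi')\de\m.
\end{equation}
Let $\tau>0$ be such that $A:=\{\psi-\psi'\geq\tau\}$ has positive measure. Normalize the measure of Step 2 and call its marginals $\mu_0,\mu_1$. Since $c_1-\di^2/2$ is a sum of functions of one variable, the $\di^2$-optimal couplings of $\mu_0$ and $\mu_1$ are exactly those concentrated on $\Gamma$. Let $\Pi$ satisfy \eqref{eq:cd}. Then
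\[
\Ent(\mu_t)\le-\log\m(A)-t\log(1+s),
\]
so every set of full $\mu_t$-measure has $\m$-measure at least $(1+s)^t\m(A)$. For $\Pi$-a.e.\ $\gamma$ we have $(\gamma_0,\gamma_1)\in\Gamma$, and therefore
\[
Q_t\psi(\gamma_t)\geq Q_1\psi(\gamma_1)-c_{1-t}(\gamma_t,\gamma_1)=\psi(\gamma_0)+c_t(\gamma_0,\gamma_t)\geq Q_t\psi'(\gamma_t)+\tau.
\]
Thus $\m(\{Q_t\psi-Q_t\psi'\geq\tau\})\geq(1+s)^t\m(\{\psi-\psi'\geq\tau\})$. Integrating in $\tau$ gives
\[
\G_t(\psi')-\G_t(\psi)\geq\big((1+s)^t-1\big)\int(\psi-\psi')\de\m,
\]
and \eqref{eq:subharmonic} follows from \eqref{eq:short}.

\emph{Step 4: integration in $s$.} The operator $Q_1$ is monotone and commutes with minima, so
\[
\G_1(\psi\wedge\psi')+\G_1(\psi\vee\psi')\le\G_1(\psi)+\G_1(\psi').
\]
For $s<s'$, compare $\psi_s$ with $\psi_s\vee\psi_{s'}$, and $\psi_{s'}$ with $\psi_s\wedge\psi_{s'}$. Adding the two inequalities gives $(s'-s)\int(\psi_{s'}-\psi_s)^+\de\m\le0$, that is, $\psi_{s'}\le\psi_s$.

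Set $I(s):=\int(\psi_s-\phi)\de\m$. Given $0<s_0<\dots<s_k$, apply \eqref{eq:subharmonic} to consecutive terms of the chain $\psi_{s_0}\geq\dots\geq\psi_{s_k}\geq\phi$. Summing by parts and using $\E\geq0$, we get
\[
\E(\phi)\geq\sum_{i=1}^kI(s_i)\log\frac{1+s_i}{1+s_{i-1}},\qquad\text{hence}\qquad\E(\phi)\geq\int_0^\infty\frac{I(s)}{1+s}\de s.
\]
Finally, $M$ is concave with supergradient $I(s)$ at $s$, and $M(s)\le s\|\phi\|_1$ by testing with $\psi=0$. So $M(s)=\int_0^sI$, and \eqref{eq:energy} follows from Fubini's theorem.
\end{proof}

\section{Commutation of the vector fields}\label{sec:weak}

In this section we apply Proposition \ref{prop:energy} to small perturbations of a linear function. The information we gain depends on the second-order behavior of $H$, which we study first.

\subsection{Blow-ups of the norm}\label{sec:blowups}

\begin{definition}\label{def:blowup}
Let $v$ be extreme. A \emph{blow-up at $v$} is a sequence $(\xi_j,v_j,\eps_j,a_j)$, with $v_j\in\partial H(\xi_j)$, $v_j\to v$ and $\eps_j,a_j\to0^+$, such that the functions $h_j(p):=h_{\xi_j,v_j}(\eps_jp)/(\eps_ja_j)$ satisfy
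\begin{equation}\label{eq:blowup}
\limsup_{j\to\infty}\sup_{\|p\|_*\le\lambda}h_j(p)=o(\lambda)\qquad\text{as }\lambda\to0.
\end{equation}
A vector $w$ is a \emph{direction} of the blow-up if there are $w_j\to w$ with $\sup_jh_j^*(w_j)<\infty$. We call $v$ \emph{round} if $v$ and the directions of some blow-up at $v$ span $V$. The norm is \emph{round} if its round vectors span $V$.
\end{definition}

We will use the following observation. If convex functions $g_j$ converge near $p$ to a function differentiable at $p$ with gradient $w$, then any $w_j\in\partial g_j(p)$ converge to $w$, and $g_j^*(w_j)=p(w_j)-g_j(p)$ is bounded.

Identify $V$ and $V^*$ with $\R^n$. Write the distributional Hessian of $H$ as $D^2H=\mathsf A\,\varsigma$, where $\varsigma:=|D^2H|$.

\begin{lemma}\label{lem:blowups}
\begin{itemize}
\item[(i)] Let $\xi\neq0$ and suppose that $P:=\partial H(\xi)$ is a polytope. At each vertex $v$ of $P$ there is a blow-up whose directions span $P-v$.
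\item[(ii)] For $\varsigma$-a.e.\ $\xi$ there is a blow-up, at some $v\in\partial H(\xi)$, whose directions span a space containing $\im\mathsf A(\xi)$. Moreover, either $\partial H(\xi)=\{v\}$, or $\partial H(\xi)$ is a segment and $\im\mathsf A(\xi)$ is the line parallel to it.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The set $P$ is a face of a ball, so $v$ is extreme. Choose $\zeta\in V^*$ whose maximum on $P$ is attained only at $v$. Take $\eps_j\to0$, $\xi_j:=\xi+\eps_j\zeta$ and $v_j\in\partial H(\xi_j)$. The functions $(H(\xi+\eps p)-H(\xi))/\eps$ converge locally uniformly to the support function of $P$. Hence $v_j\to v$ and
\[
g_j(p):=\eps_j^{-1}h_{\xi_j,v_j}(\eps_jp)\to\max_{z\in P}\,(\zeta+p)(z-v).
\]
The limit vanishes near $p=0$, so \eqref{eq:blowup} holds for $h_j=g_j/a_j$ if $a_j\le1$ tends to $0$ slowly enough. For each vertex $z$ of $P$, the vector $z-v$ is a gradient of the limit. It is a direction because $h_j^*\le g_j^*$.

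(ii) We use the structure of $BV$ maps \cite[Ch.\ 3]{AFP}. For $\varsigma$-a.e.\ $\xi$, we have $\xi\neq0$ and $\nabla H$ has either an approximate jump or an approximate limit at $\xi$. At a jump point, $\partial H(\xi)$ is the segment joining the two traces, and $\im\mathsf A(\xi)$ is $\varsigma$-a.e.\ the line parallel to it. So (i) applies.

Otherwise $\partial H(\xi)=\{v\}$, and $v$ is extreme. Discarding a null set, we may assume that $\xi$ is a Lebesgue point of $\mathsf A$ with respect to $\varsigma$, and that $\varsigma(B(\xi,\eps_j))\geq c\,\varsigma(B(\xi,2\eps_j))>0$ along a sequence $\eps_j\to0$. Put
\[
a_j:=\eps_j^{1-n}\varsigma(B(\xi,2\eps_j))\le C\sup_{B(\xi,3\eps_j)}|\nabla H-v|\to0.
\]
The convex functions $H(\xi+\eps_jp)/(\eps_ja_j)$ have Hessians of mass $1$ on $B(0,2)$. After subtracting affine functions, a subsequence converges locally uniformly on this ball to a convex function $H_\infty$, with $D^2H_\infty=\mathsf A(\xi)\varsigma_\infty$ and $\varsigma_\infty\neq0$.

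Let $q$ be a differentiability point of $H_\infty$, and take $\xi_j:=\xi+\eps_jq$ and $v_j\in\partial H(\xi_j)$. Then $v_j\to v$ and $h_j(p)\to H_\infty(q+p)-H_\infty(q)-p\cdot\nabla H_\infty(q)$, which gives \eqref{eq:blowup}. All the vectors $\nabla H_\infty(q')-\nabla H_\infty(q)$ are directions, and they span $\im\mathsf A(\xi)$.
\end{proof}

\begin{lemma}\label{lem:span}
Let $\omega$ be an alternating bilinear form on $V$ such that $\omega(v,w)=0$ whenever $w$ is a direction of a blow-up at $v$. Then $\omega=0$.
\end{lemma}

\begin{proof}
Write $\omega(v,w)=Sv\cdot w$, with $S$ skew-symmetric. By Lemma \ref{lem:blowups}(ii), $\mathsf A(\xi)Sv=0$ for $\varsigma$-a.e.\ $\xi$ and all $v\in\partial H(\xi)$. Let $H_\eps$ be a mollification of $H$, let $v_\eps:=\nabla H_\eps$, and let $0\le\chi\in C_c^\infty(\R)$. The vector field $\chi(H_\eps)Sv_\eps$ has compact support and zero divergence. Testing it against the gradient of $\xi\cdot Sv_\eps(\xi)$, we find
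\[
\int\chi(H_\eps)|Sv_\eps|^2\de\xi\le C\int\chi(H_\eps)|D^2H_\eps\,Sv_\eps|\de\xi\le C\int_{B(0,R)}\sup_{B(\zeta,\eps)}|\mathsf A(\zeta)Sv_\eps|\de\varsigma(\zeta),
\]
with $C$ and $R$ independent of $\eps$. The values of $v_\eps$ on $B(\zeta,\eps)$ accumulate only in $\partial H(\zeta)$, so the right-hand side tends to $0$. Hence $S\nabla H=0$ almost everywhere, and $S=0$.
\end{proof}

\begin{prop}\label{prop:round}
The norm of $V$ is round in each of the following cases:
\begin{itemize}
\item[(i)] its unit ball has an $(n-1)$-dimensional face which is a polytope;
\item[(ii)] the Alexandrov Hessian of $H$ is non-degenerate on a set of positive measure, which holds if $H$ is strongly convex or $C^{1,1}$;
\item[(iii)] $n\le2$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The vertices of the face span $V$ and are round by Lemma \ref{lem:blowups}(i).

(ii) At a point $\xi$ of this set, take $\xi_j=\xi$ and $a_j=\eps_j$. Then $h_j$ converges to a positive definite quadratic form, so $\nabla H(\xi)$ is round. These vectors do not lie in a hyperplane, as otherwise the Hessian would be degenerate at the density points of the set. The hypothesis is clear for strongly convex $H$. For $H\in C^{1,1}$ it follows from the area formula, because $\nabla H$ is onto.

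(iii) The case $n=1$ is covered by (ii), so let $n=2$. By (i) we may assume that $H\in C^1$. Suppose that all round vectors lie on a line $\ell$. On the open set $\{\nabla H\notin\ell\}$, Lemma \ref{lem:blowups}(ii) gives $\im\mathsf A\subset\R\nabla H$ at $\varsigma$-a.e.\ point. By the chain rule, $\nabla H/|\nabla H|$ is locally constant there, so it takes countably many values. This is impossible, since $\nabla H$ is onto.
\end{proof}

\subsection{Differentiating a flow}

\begin{prop}\label{prop:derivative}
Consider a blow-up at $v$, with directions $w^1,\dots,w^r$ and corresponding sequences $w^i_j\to w^i$. Put $w^0:=v$ and $w^0_j:=v_j$, and let $U_t$ be the group generated by $v$. For every $f\in\A$ and $\alpha\in C_c^1(0,1)$ there are $G_j\in\Lip_c$ such that, in $L^1$,
\[
G_j\to\int_0^1\alpha(t)U_tf\de t,\qquad X_{w^i_j}G_j\to\int_0^1\alpha(t)U_tX_{w^i}f\de t\quad\text{for }i=0,\dots,r.
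\]
\end{prop}

\begin{proof}
Fix $\lambda\in(0,1)$, $J$ and $\delta$, and let $\Psi,\hat f,m_J$ be as in Subsection \ref{sec:affine}. The constants $C$ below do not depend on these parameters.

Apply Proposition \ref{prop:energy} with the pair $(\xi_j,v_j)$ to $\phi=\lambda\eps_jf$, and set $u_j(t,\cdot):=Q_t\psi_1/(\lambda\eps_j)$. These functions are uniformly bounded and supported in a fixed bounded set. By \eqref{eq:sub} and \eqref{eq:blowup}, for large $j$,
\begin{equation}\label{eq:uj}
\|D_{v_j}u_j\|_1+\|u_j(0,\cdot)-f\|_1\le\frac{2a_j}\lambda\int h_j(\lambda\,df)\de\m\le a_j\kappa(\lambda),
\end{equation}
where $\kappa(\lambda)\to0$ as $\lambda\to0$. By \eqref{eq:drift} and \eqref{eq:stability}, $u_j\to U_tf$ in $L^1([0,1]\times\Y)$. Define
\[
F_j(t,y):=\Psi\big(\pi y-tv_j,\,u_j(t,y)\big),\qquad G_j:=\int_0^1\alpha(t)F_j(t,\cdot)\de t.
\]
Then $F_j\to U_t\hat f$ and $D_{v_j}F_j=\partial_\tau\Psi\,D_{v_j}u_j\to0$ in $L^1$. Hence $G_j\to\int\alpha\,U_t\hat f\de t$ and
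\[
X_{v_j}G_j=\int_0^1\big(\alpha D_{v_j}F_j+\alpha'F_j\big)\de t\to\int_0^1\alpha'U_t\hat f\de t=\int_0^1\alpha\,U_tX_v\hat f\de t.
\]

Now let $w=w^i$ and $w_j=w^i_j$, with $i\geq1$. Inequality \eqref{eq:sub} for the vector $a_jw_j$ gives
\begin{equation}\label{eq:onesided}
X_{w_j}u_j\le\frac{h_j^*(w_j)}\lambda+\frac{|D_{v_j}u_j|}{a_j}.
\end{equation}
Write $X_{w_j}F_j=Z_j+R_j$, with $Z_j:=\partial_z\Psi\,w_j$ and $R_j:=\partial_\tau\Psi\,X_{w_j}u_j$, both evaluated at $(\pi-tv_j,u_j)$. By \eqref{eq:window}, $\int\partial_\tau\Psi(\pi,f)\de\m\le m_J$. So \eqref{eq:uj} and \eqref{eq:onesided} yield
\[
\limsup_j\|R_j^+\|_1\le Cm_J/\lambda+\kappa(\lambda).
\]
On the other hand, $Z_j\to U_tZ$ in $L^1$, where $Z:=X_w\hat f-\partial_\tau\Psi(\pi,f)X_wf$ satisfies $\|Z-X_w\hat f\|_1\le Cm_J$. By \eqref{eq:parts}, both $Z_j+R_j$ and $X_w\hat f$ have integral zero, so $\limsup_j|\iint R_j|\le Cm_J$. This controls the negative part of $R_j$ as well, and we obtain
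\[
\limsup_j\|X_{w_j}F_j-U_tX_w\hat f\|_1\le Cm_J/\lambda+2\kappa(\lambda).
\]
Choose $\lambda$ small, then $J$ large, and then $\delta$ small according to \eqref{eq:hat}. A diagonal argument concludes the proof.
\end{proof}

\begin{corollary}\label{cor:weak}
For all $v,w\in V$ and $f,g\in\Lip_c$, we have $\langle X_vf,X_wg\rangle=\langle X_wf,X_vg\rangle$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:dense} we may take $f\in\A$. The difference of the two sides is an alternating form in $(v,w)$, so by Lemma \ref{lem:span} we may assume that $w$ is a direction of a blow-up at $v$. Pass to the limit in $\langle X_{w_j}G_j,g\rangle+\langle G_j,X_{w_j}g\rangle=0$. Since $\alpha$ is arbitrary,
\[
\langle X_wf,U_{-t}g\rangle+\langle U_tf,X_wg\rangle=0\qquad\forall\,t\in[0,1].
\]
Differentiating at $t=0$ gives the claim.
\end{proof}

\section{Commutation of the flows and rigidity of models}\label{sec:strong}

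We call $v$ \emph{regular} if $v=\nabla H(\xi)$ at a point $\xi\ne0$ where $H$ has a second-order Taylor expansion. Regular vectors are extreme, and their non-zero multiples are regular. They span $V$, by Alexandrov's theorem.

\subsection{Lipschitz approximation of a regular flow}

\begin{prop}\label{prop:sharp}
Let $v$ be regular and $f\in\A$. Fix $J$ and $\delta$, and let $\hat f,m_J$ be as in Subsection \ref{sec:affine}. For small $\eps>0$ there are uniformly bounded, compactly supported Lipschitz functions $F^\eps$ on $[0,1]\times\Y$ such that
\[
\limsup_{\eps\to0}\,\eps\sup_t\Lip(F^\eps_t)\le C,\qquad\limsup_{\eps\to0}\frac{\|F^\eps_0-\hat f\|_1+\|D_vF^\eps\|_1}\eps\le Cm_J,
\]
where $C$ does not depend on $J$ and $\delta$.
\end{prop}

\begin{proof}
Let $v=\nabla H(\xi)$. Then $\eps^{-2}h(\eps p)$ converges locally uniformly to a quadratic form $\mathsf q(p)$. Apply Proposition \ref{prop:energy} to $\phi=\eps f$, and note that $\eps^{-2}\E(\phi)\to e:=\int\mathsf q(df)\de\m$. For $s>0$ put
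\[
g:=\frac{\psi_s-\phi}{\eps^2}\geq0,\qquad\Delta:=\frac{\psi_s-(Q_1\psi_s)\circ\Phi_1}{\eps^2}\geq0,\qquad\text{so that}\quad\frac{M(s)}{\eps^2}=\int(\Delta+sg)\de\m.
\]

\emph{Step 1: $\liminf_{\eps\to0}\eps^{-2}M(s)\geq e$ for every $s$.} Fix $k\geq1$ and choose $w\in\partial h(\eps q_k)$, so that $w\to0$ as $\eps\to0$. Consider the Markov kernel that sends $x$ to $x':=\gamma_0$, where $\gamma$ has the law $\eta_{v+w}$ conditioned on $\gamma_1=\Phi_1(x)$. It preserves $\m$, and $\pi x'=\pi x-w$. By \eqref{eq:stability} applied to $1_{O_k}$, the mass of the transitions that leave $O_k$ tends to $0$.

We have $Q_1\psi_s(\Phi_1x)\le\psi_s(x')+h^*(w)$ and $h^*(w)=\eps q_k(w)-h(\eps q_k)$. If $x,x'\in O_k$, then $\phi(x')=\phi(x)-\eps q_k(w)$, and therefore
\begin{equation}\label{eq:step}
\Delta(x)\geq\eps^{-2}h(\eps q_k)+g(x)-g(x').
\end{equation}
Run the stationary chain for a fixed number $l\geq1/s$ of steps. The paths that stay in $O_k$ have mass $\m(O_k)-o(1)$. Summing \eqref{eq:step} along them and integrating, we get
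\[
l\int_{O_k}\Delta\de\m\geq l\,\eps^{-2}h(\eps q_k)\big(\m(O_k)-o(1)\big)-\int_{O_k}g\de\m.
\]
Thus $\liminf\int_{O_k}(\Delta+sg)\de\m\geq\mathsf q(q_k)\m(O_k)$, and we sum over $k$.

\emph{Step 2: strong convergence.} The weight in \eqref{eq:energy} has integral $1$, and $M$ is non-decreasing. So Step 1 and Fatou's lemma force $\eps^{-2}M(s)\to e$ for every $s$. From now on take $s=1$. Testing $M(1/2)$ with $\psi_1$ gives
\[
\int g\de\m\le2\eps^{-2}\big(M(1)-M(1/2)\big)\to0,\qquad\text{hence}\qquad\int\Delta\de\m\to e.
\]
By \eqref{eq:step}, $(\mathsf q(df)-\Delta)^+\to0$ in measure, and so in $L^1$. Therefore $\Delta\to\mathsf q(df)$ in $L^1$.

\emph{Step 3: conclusion.} Set $F^\eps(t,y):=\Psi(\pi y-tv,\,Q_t\psi_1(y)/\eps)$. The Lipschitz bound follows from Proposition \ref{prop:energy} and $\partial_\tau\Psi\le1$. Moreover, $\|F^\eps_0-\hat f\|_1\le\eps\|g\|_1=o(\eps)$.

Along the $v$-line starting at $x$, the first argument of $\Psi$ is constant, and the second decreases from $f(x)+\eps g(x)$ by the amount $\eps\Delta(x)$. So the variation of $F^\eps$ along this line is at most $\eps\Delta(x)$. By \eqref{eq:window}, it is zero if $x\in O_0\cup\dots\cup O_J$ and $\eps(g+\Delta)(x)\le\delta$. The last condition fails on a set of measure $o(1)$. Since $\Delta$ converges in $L^1$,
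\[
\limsup_{\eps\to0}\eps^{-1}\|D_vF^\eps\|_1\le\sum_{k>J}\mathsf q(q_k)\m(O_k)\le Cm_J.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:commute}
The flows of any two regular vectors commute.
\end{prop}

\begin{proof}
Let $v$ be regular, with group $U_t$. We first show that
\begin{equation}\label{eq:strong}
\langle U_1X_wf,g\rangle+\langle U_1f,X_wg\rangle=0\qquad\forall\,w\in V,\quad\forall\,f,g\in\Lip_c.
\end{equation}
By Lemma \ref{lem:dense} we may take $f,g\in\A$. Let $F=F^\eps$ be given by Proposition \ref{prop:sharp} for $v$ and $f$. Let $G$ be given by the same proposition for $-v$ and $g$, followed by the substitution $t\mapsto1-t$. By \eqref{eq:drift}, $F_1\to U_1\hat f$ and $G_0\to U_{-1}\hat g$ in $L^1$ as $\eps\to0$.

Consider $P(t):=\langle X_wF_t,G_t\rangle$. By \eqref{eq:parts},
\[
P(t+\tau)-P(t)=\langle X_wF_{t+\tau},G_{t+\tau}-G_t\rangle-\langle F_{t+\tau}-F_t,X_wG_t\rangle,
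\]
and $t\mapsto X_wF_t$ is weakly continuous in $L^2$. So $P$ is Lipschitz and, for a.e.\ $t$,
\[
P'=\langle X_wF,\partial_tG\rangle-\langle\partial_tF,X_wG\rangle=\langle X_wF,D_vG\rangle-\langle D_vF,X_wG\rangle,
\]
where the second equality is Corollary \ref{cor:weak}. At the endpoints,
\[
P(0)=\langle X_w\hat f,G_0\rangle-\langle F_0-\hat f,X_wG_0\rangle,\qquad P(1)=-\langle F_1,X_w\hat g\rangle+\langle X_wF_1,G_1-\hat g\rangle.
\]
Both terms of $P'$, and the last terms of $P(0)$ and $P(1)$, pair a function bounded by $C/\eps$ with an $L^1$ error from Proposition \ref{prop:sharp}. Letting $\eps\to0$, we obtain
\[
|\langle U_1X_w\hat f,\hat g\rangle+\langle U_1\hat f,X_w\hat g\rangle|\le C\big(m_J(f)+m_J(g)\big).
\]
Now \eqref{eq:strong} follows by letting $\delta\to0$, using \eqref{eq:hat}, and then $J\to\infty$.

Next, let $w$ be regular too, with group $U'_t$, and construct $F$ and $G$ with $w$ in place of $v$. By \eqref{eq:strong},
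\[
\tfrac{\mathrm d}{\mathrm dt}\langle U_1F_t,G_t\rangle=\langle U_1D_wF,G\rangle+\langle U_1F,D_wG\rangle,
\]
and the time integral of the right-hand side is $O(\eps)$. Hence $\langle U_1U'_1\hat f,\hat g\rangle=\langle U'_1U_1\hat f,\hat g\rangle$, and $U_1U_1'=U_1'U_1$ by density. Replacing $v$ and $w$ by their multiples concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:model}}

\emph{Step 1: construction of the flats.} Choose a basis $v_1,\dots,v_n$ of regular vectors. For $z=\sum t_iv_i$, let $\Phi^z$ be the composition of their flows at times $t_i$. By Proposition \ref{prop:commute}, these measure-preserving maps satisfy, almost everywhere,
\[
\Phi^{z+z'}=\Phi^z\circ\Phi^{z'},\qquad\pi\Phi^zx=\pi x+z,\qquad\di(x,\Phi^zx)\le C\|z\|.
\]
Extending by continuity from rational coordinates, we may assume that $z\mapsto\Phi^zx$ is Lipschitz for a.e.\ $x$. Given a Lipschitz $f$, Fubini's theorem shows that $\Phi^zx$ is a differentiability point of $f$ for a.e.\ $(x,z)$. There
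\begin{equation}\label{eq:leaf}
\nabla_z\big(f(\Phi^zx)\big)=df(\Phi^zx).
\end{equation}
Apply this to the distance functions from a countable dense set. It follows that $z\mapsto\Phi^zx$ is $1$-Lipschitz, and so isometric, because $\pi$ is $1$-Lipschitz.

Thus $\iota^x(z):=\Phi^{z-\pi x}x$ is an isometric section of $\pi$ through $x$, and $x\mapsto\iota^x$ is invariant under the action. Take $0\le\chi\in C_c(V)$ with integral $1$, and let $\nu$ be the image of $(\chi\circ\pi)\m$ under $x\mapsto\iota^x$. For $f\geq0$,
\[
\iint f(\iota(z))\de z\de\nu(\iota)=\iint f(\Phi^zx)\chi(\pi x)\de\m(x)\de z=\iint f(y)\chi(\pi y-z)\de z\de\m(y)=\int f\de\m.
\]
This proves \eqref{eq:flats}.

\emph{Step 2: round norms.} Let $\mathsf W$ be the closure of $\{(f,df):f\in\Lip_c\}$ in $L^1(\Y;\R\times V^*)$. Let $v$ be round. In Proposition \ref{prop:derivative} we can choose $w^0,\dots,w^{n-1}$ to be a basis, and then $(G_j,dG_j)\to\int\alpha\,U_t(f,df)\de t$, where $U_t$ acts on each component. Since $\alpha$ is arbitrary, Lemma \ref{lem:dense} gives $U_t\mathsf W\subset\mathsf W$ for $t\in[0,1]$. As $-v$ is round too, this holds for all $t$.

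By the uniqueness in Lemma \ref{lem:flow}, the flow of $v$ is $\Phi^{tv}$. Round vectors span $V$, so $\mathsf W$ is invariant under every $\Phi^z$. For $f\in\Lip_c$ and $R>0$, we deduce
\[
\int_{\|z\|\le R}(f,df)\circ\Phi^z\de z\in\mathsf W.
\]
On any given ball, for large $R$, the first component is $x\mapsto\int f\de\iota^x_\#\Leb^n$, and the second vanishes by \eqref{eq:leaf}. Inequality \eqref{eq:poincare} extends to $\mathsf W$, so the first component is a.e.\ constant. Hence the measure $\iota^x_\#\Leb^n$ is the same for a.e.\ $x$. By \eqref{eq:flats}, $\Y=\spt\m$ is a single copy of $V$.

\emph{Step 3: the case $\Haus^{n+1}(\Y)=0$.} By Eilenberg's inequality, $\Haus^1(\pi^{-1}(z_0))=0$ for a.e.\ $z_0\in V$. We show that such a fiber is a point. Then all continuous sections of $\pi$ coincide, and \eqref{eq:flats} concludes the proof.

Take $y\in\pi^{-1}(z_0)$. There are arbitrarily small $\rho>0$ such that the sphere of radius $\rho$ about $y$ misses the fiber. By compactness it misses $\pi^{-1}(B_0)$, for some open ball $B_0\subset V$ centered at $z_0$. Consider the invariant set
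\[
E:=\{x:\iota^x(z_0)\in B(y,\rho)\}.
\]
It is bounded over bounded subsets of $V$. Since $\iota^x(B_0)$ is connected, $E$ coincides with $B(y,\rho)$ almost everywhere in $\pi^{-1}(B_0)$. Call an open ball $B\subset V$ \emph{good} if $1_E$ has a locally constant representative on $\pi^{-1}(B)$. Then $B_0$ is good.

We claim that if $B$ is good and $v$ is regular, then $B+v$ is good. Let $B'$ be a smaller concentric ball. Take $\chi\geq0$ continuous, compactly supported in $B$, equal to $1$ on $B'$, and with finitely many affine pieces. Then $f:=-(\chi\circ\pi)1_E$ belongs to $\A$, and $m_J=0$ for some $J$. Proposition \ref{prop:sharp} and \eqref{eq:drift} give
\[
\|F_1^\eps-U_1\hat f\|_1=o(\eps),\qquad\Lip(F^\eps_1)\le C/\eps.
\]
For small $\delta$, on $T:=\pi^{-1}(B'+v)$ the function $U_1\hat f$ vanishes outside $E$ and is at most $-1/2$ on $E$. Let $\Theta$ be Lipschitz, equal to $1$ on $(-\infty,-3/8]$ and to $0$ on $[-1/8,\infty)$. Then $\Theta(F^\eps_1)\to1_E$ in $L^1(T)$, and
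\[
\int_T\lip\Theta(F_1^\eps)\de\m\le\frac C\eps\,\m\big(\{|F^\eps_1-U_1\hat f|\geq1/8\}\big)\to0.
\]
By \eqref{eq:poincare}, $1_E$ is a.e.\ constant on small balls in $T$. This proves the claim.

It follows that every translate of $B_0$ is good. As $\Y$ is connected and $\m(E)>0$, the set $E$ has full measure. Hence $\pi^{-1}(B_0)\subset\bar B(y,\rho)$. Since $\rho$ is arbitrarily small, the fiber is $\{y\}$. \qed

\section{Tangents and rectifiability of $\cd(K,N)$ spaces}

In this section $(\X,\di,\m)$ is a $\cd(K,N)$ space. Let $n(x)$ be the largest rank of a linear structure on a tangent at $x$.

\begin{lemma}\label{lem:maximal}
For a.e.\ $x$ we have $\dim T_x\X\le n(x)\le N$, and every tangent at $x$ with a linear structure of rank $n(x)$ is a model.
\end{lemma}

\begin{proof}
The lower bound is Theorem \ref{thm:CKS}. Let $\pi:\Y\to V$ be a linear structure of rank $n$ on a tangent. At time $1$, the $v$-lines starting in $B(y,1)$ fill a set of measure at least $\m_\Y(B(y,1))$. These sets are disjoint when $v$ ranges in a $3$-separated set. So $\m_\Y(B(y,R))\geq cR^n$ for large $R$, and $n\le N$ by (T1).

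Now let $n=n(x)$, where $x$ satisfies (T2). By Theorem \ref{thm:CKS} applied to $\Y$, the analytic dimension of $\Y$ is at most $n$ almost everywhere. By \eqref{eq:slope}, the linear map $\xi\mapsto d(\xi\circ\pi)(y)$ is injective for a.e.\ $y$, and so it is bijective. This means that $(\Y,\pi)$ is a chart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangent}]
Apply Theorem \ref{thm:model} to a tangent with a linear structure of rank $n(x)$. By \eqref{eq:flats} the isometric sections of $\pi$ cover a dense set, and by the Arzel\`a--Ascoli theorem they cover $\Y$. If $n>N-1$, then $\Haus^{n+1}(\Y)=0$ by (T1). When $\pi$ is an isometry, \eqref{eq:flats} identifies the measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:normed}]
Let $\pi:\Y\to V$ be the model just constructed.

(a) Either $n\le2$ and the norm is round, or $n=3>N-1$.

(b) Both inequalities are scale invariant, and they pass to $\Y$ by (T3). For the upper bound one takes recovery sequences for $f$ and $g$, and for the lower bound one takes them for $f+g$ and $f-g$. Test the inequality on $\Y$ with
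\[
f=\chi\,\mathrm{dist}(\xi\circ\pi,\delta\mathbb Z),\qquad g=\chi\,\mathrm{dist}(\zeta\circ\pi,\delta\mathbb Z),\qquad\chi\in\Lip_c.
\]
Letting $\delta\to0$, we find that $H(\xi+\zeta)+H(\xi-\zeta)-2H(\xi)-cH(\zeta)$ has the same sign for all $\xi,\zeta$. So $H$ is strongly convex or $C^{1,1}$, and the norm is round.

(c) By \cite{LD}, for a.e.\ $x$ the space $\Y$ is isometric to a sub-Finsler Carnot group. Let $V_1$ be its first layer. A non-zero linear function of the horizontal coordinates has positive slope everywhere, so $n\geq\dim V_1$. A Pansu differential of an isometric embedding $V\to\Y$ maps $V$ injectively onto an abelian subspace of $V_1$. Hence $V_1$ is abelian, and $\Y$ is a normed space of dimension $n$. In particular $\Haus^{n+1}(\Y)=0$, and Theorem \ref{thm:model} applies.
\end{proof}

The proof of the last lemma is modeled on the chained Bell inequalities \cite{BC}.

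\begin{lemma}\label{lem:one}
If $x$ is a density point of a one-dimensional chart $U$, then $n(x)\le1$.
\end{lemma}

\begin{proof}
Suppose that rescalings $(\X_j,\m_j)$ at $x$ converge, inside a common proper metric space, to a space $\Y$ with a linear structure of rank at least $2$. Choose a plane in $V^*$, and unit covectors $\xi_0,\dots,\xi_k=-\xi_0$ in order along its unit circle. Extend each $\xi_i\circ\pi$ to a $1$-Lipschitz function $g_i$ on the common space, with $g_k=-g_0$, and set $b_i:=(g_i+g_{i+1})/2$.

At a.e.\ point of $U\subset\X_j$, the differentials $dg_i$ lie in the unit ball of a one-dimensional space. Since $dg_k=-dg_0$, two consecutive ones have non-positive product. Therefore
\[
\sum_{i<k}\big(1-(\lip b_i)^2\big)\geq\tfrac34\qquad\text{a.e.\ on }U,
\]
and each term is non-negative on all of $\X_j$. Let $\chi$ be a Lipschitz cut-off at the base point. Applying (T3) to $\chi\,\mathrm{dist}(b_i,\delta\mathbb Z)$ and letting $\delta\to0$, we obtain
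\[
\Big\|\frac{\xi_i+\xi_{i+1}}2\Big\|_*^2\int\chi^2\de\m_\Y\le\liminf_j\int\chi^2(\lip b_i)^2\de\m_j.
\]
Since $x$ is a density point of $U$, it follows that
\[
\frac34\le\sum_{i<k}\Big(1-\Big\|\frac{\xi_i+\xi_{i+1}}2\Big\|_*^2\Big)\le\frac12\sum_{i<k}(\xi_{i+1}-\xi_i)(v_{i+1}-v_i),
\]
where $v_i$ is a subgradient at $\xi_i$ of the restriction of $H$ to the plane. The $v_i$ lie in order along a fixed convex curve, so $\sum|v_{i+1}-v_i|$ is bounded independently of the partition. The right-hand side thus tends to $0$ with the mesh, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
Let $(U,\varphi)$ be a chart of dimension $n$, with $n=1$ or $n>N-1$. By Lemmas \ref{lem:maximal} and \ref{lem:one}, $n(x)=n$ for a.e.\ $x\in U$. So at a.e.\ $x\in U$ every tangent, with the limit of $\varphi$ given by Theorem \ref{thm:CKS}, is a model. Either its norm is round or its $\Haus^{n+1}$-measure vanishes. By Theorem \ref{thm:model}, the limit of $\varphi$ is an isometry onto $T_x\X$.

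Given $y_j\to x$, rescale by $r_j=\di(x,y_j)$. This shows that
\[
\lim_{y\to x}\frac{\|\varphi(y)-\varphi(x)\|_{T_x\X}}{\di(x,y)}=1.
\]
Hence almost all of $U$ is covered by the sets
\[
U_k:=\{x\in U:|\varphi(y)-\varphi(x)|\geq\di(x,y)/k\text{ for all }y\in B(x,1/k)\},
\]
and $\varphi$ is bi-Lipschitz on every subset of $U_k$ of diameter less than $1/k$. By \cite{DMR}, $\varphi_\#(\m|_U)\ll\Leb^n$ for every chart, and so $\m|_U\ll\Haus^n$.

Finally, the analytic dimension is at least $1$ almost everywhere, because distance functions have slope $1$. If $N<3$, it equals $1$ or $2$ by Lemma \ref{lem:maximal}, and $2>N-1$.
\end{proof}

\end{document}
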